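# Ornstein theory for quantum lattice systems and free fermions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the finite-entropy $\mathbb Z^d$-actions on $\mathbb Z_2$-graded von Neumann algebras that can be approximated by independent matrix blocks. The complete invariant is the entropy together with a countable subgroup of $\mathbb R^\times$. A finitely dependent system of finite entropy belongs to this class exactly when the centres of its local algebras have zero entropy density. As consequences, we classify product shifts on type III factors, show that the Jones shifts of index at most 4 are Connes–Størmer Bernoulli shifts, and classify by entropy the Bogoliubov automorphisms of the hyperfinite II$_1$ factor with absolutely continuous spectrum. Ornstein's factor theorem, however, fails. The isomorphisms arise as generic points of a space of fermionic transport plans.

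## 1. Introduction

### 1.1 Previous results

Duvenhage, van Zyl and Zurlo [DZZ] define Wasserstein distances between dynamical systems on graded von Neumann algebras. They show that, for suitable generating coordinates, distance zero forces isomorphism. Their transport plans are analogues of joinings, and their distances are analogues of Ornstein's $\bar d$. Classically, these notions lead to Ornstein theory: Bernoulli shifts are classified by entropy [O1], and many systems not presented as products are Bernoulli [FO]. We prove quantum versions of both statements.

The best previous results known to us are these.

* Connes and Størmer [CS] introduced entropy for automorphisms of II$_1$ factors and computed it for their Bernoulli shifts. Nicoara and Popa [NP] recently proved that Connes–Størmer shifts over $\mathbb Z$ of equal entropy are conjugate. Their proof recodes the underlying classical Bernoulli shifts, and it preserves the Cartan subalgebras.
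* Pimsner and Popa [PP] identified the shift on Jones projections of index greater than 4 with a Connes–Størmer shift.
* Størmer and Voiculescu [SV] computed the entropy of Bogoliubov automorphisms.
* Golodets and Neshveyev [GN] constructed non-conjugate K-systems of type III$_1$ with equal entropy.

Our theorems assume neither a classical model nor a trace.

### 1.2 Definitions

A *probability algebra* is a von Neumann algebra with separable predual, a possibly trivial $\mathbb Z_2$-grading $\gamma$, and an even faithful normal state $\varphi$. Put $\langle y,x\rangle=\varphi(y^*x)$ and $\|x\|_2^2=\langle x,x\rangle$. The following conventions hold throughout.

* Subalgebras are unital and invariant under $\gamma$ and the modular group $\sigma$. Each subalgebra $A$ thus has a state-preserving conditional expectation $E_A$.
* Embeddings and isomorphisms preserve the unit, state, grading and modular group.
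* Tensor products of algebras are graded. Subalgebras are *independent* if they graded-commute and $\varphi$ factorizes over them.

A *system* is a probability algebra with an action $\alpha$ of $\mathbb Z^d$ by isomorphisms. We write $\varphi$ and $\alpha$ for every state and action. For trivially graded II$_1$ factors with their traces, isomorphism of systems is ordinary conjugacy.

An element $x$ is *homogeneous of degree* $t\in\mathbb R^\times$ if $\sigma_s(x)=|t|^{is}x$ and $\gamma(x)=\operatorname{sgn}(t)x$. Let $\Gamma(M)$ be the group generated by the degrees of the nonzero homogeneous elements of $M$.

For finite-dimensional $A$, let $S(A)$ be the von Neumann entropy of $\varphi|_A$. Let $S_c(A)$ be the entropy of its restriction to the centre.

Put $\Lambda_L=\{0,\dots,L-1\}^d$, and write $\mathbb E_g$ for a uniform average. A *block of period $L$* is a finite-dimensional subalgebra $A$ whose translates under $L\mathbb Z^d$ are independent. Set
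$$\operatorname{err}_A(x)=\mathbb E_{g\in\Lambda_L}\|\alpha_gx-E_A\alpha_gx\|_2^2 .$$
A *block approximation* is a sequence of blocks $A_n$, with periods $L_n\to\infty$, such that $\operatorname{err}_{A_n}(x)\to0$ for all $x$. This is modelled on almost block independence [Sh]. Lemma 6 shows that
$$h(M)=\lim S(A_n)/L_n^d,\qquad h_c(M)=\lim S_c(A_n)/L_n^d$$
exist and depend only on the system. The second limit is considered only when $h(M)<\infty$.

A system $M\neq\mathbb C$ is **Bernoulli** if it has a block approximation by full matrix algebras and $h(M)<\infty$. The product shifts $(M_n(\mathbb C),\rho)^{\otimes\mathbb Z^d}$ are examples. Their restrictions to the centralizer of the state are the *Connes–Størmer shifts*.

A system is **finitely dependent** if it is generated by finite-dimensional subalgebras $M(\Lambda)$, indexed by cubes, with two properties. They are increasing and translation covariant, and for some $r$ every family of cubes at mutual distance greater than $r$ gives independent algebras. The algebras $M(\Lambda_{n-r})$, with period $n$, then form a block approximation.

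### 1.3 Results

**Theorem A (classification).**

1. Two Bernoulli systems are isomorphic if and only if they have the same $h$ and the same $\Gamma$.
2. A block approximable system $M$ embeds equivariantly in a Bernoulli system $N$ if and only if $h(M)\le h(N)$ and $\Gamma(M)\subset\Gamma(N)$.
3. Every pair $(h,\Gamma)$, with $0<h<\infty$ and $\Gamma\subset\mathbb R^\times$ a countable subgroup, is attained by a Bernoulli system.

**Theorem B (Bernoulli criterion).** A finitely dependent system $M\ne\mathbb C$ with $h(M)<\infty$ is Bernoulli if and only if $S_c(M(\Lambda_n))=o(n^d)$.

For the next theorem, let $U$ be a unitary representation of $\mathbb Z^d$ on a separable Hilbert space $H\neq0$. Let $\varrho$ be a diagonalizable operator that commutes with $U$ and has eigenvalues in $(0,1)$. The *quasi-free system* is the weak closure of $\mathrm{CAR}(H)$ in the gauge-invariant quasi-free state with covariance $\varrho$. It carries the parity grading and the action $a(f)\mapsto a(U_gf)$.

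**Theorem C (free fermions).** Suppose $U$ has absolutely continuous spectrum, with multiplicity function $m_\lambda$ on $\ker(\varrho-\lambda)$, and
$$h=\sum_\lambda\big(-\lambda\log\lambda-(1-\lambda)\log(1-\lambda)\big)\int_{\mathbb T^d}m_\lambda<\infty .$$
Here Haar measure is normalized. Then the quasi-free system is Bernoulli with entropy $h$, and $\Gamma$ is generated by the numbers $-\lambda/(1-\lambda)$.

**Corollary D.**

1. Product shifts $(M_n(\mathbb C),\rho)^{\otimes\mathbb Z^d}$ are classified by the entropy of $\rho$ and the group generated by the ratios of its eigenvalues.
2. For every $d$, the Connes–Størmer shifts are exactly the Bernoulli systems with trivial $\Gamma$. They are classified by entropy.
3. The shift $e_i\mapsto e_{i+1}$ on Jones projections of index $\kappa\in(1,4]$ is conjugate to the Connes–Størmer shift of entropy $\frac12\log\kappa$.
4. Two Bogoliubov automorphisms of the hyperfinite II$_1$ factor, given by unitaries with absolutely continuous spectrum, are conjugate if and only if their entropies agree. Infinite entropy is allowed.

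For example, (4) shows that the infinite-temperature evolution of free lattice fermions with dispersion $\cos k$, at time $\pi/2$, is conjugate to the lattice translation.

Classically, factors of Bernoulli shifts are Bernoulli [O2]. The invariant $h_c$ shows that this fails here.

**Theorem E.** Let $0<c<h$. The Connes–Størmer shift over $\mathbb Z$ of entropy $h$ has an invariant subfactor $M$ with $h(M)=h$ and $h_c(M)=c$. These subsystems are pairwise non-conjugate, and none is Bernoulli.

The classification in Corollary D(2) for $d=1$ is due to [NP]. Our proof is independent of theirs and makes no claim about Cartan subalgebras. To our knowledge, the other results are new.

**Method.** We follow the Baire category strategy of Burton and Rothstein (see [BKS]). Section 2 selects a compact space of transport plans. Sections 3 and 4 approximate any such plan by an almost multiplicative map that is equivariant only under a sublattice. Section 5 removes the sublattice, using the phases of fluctuation fields as a clock. The proof in [NP] also removes an auxiliary periodic structure, by different means.

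## 2. Tame transport plans

A *Markov map* is a normal unital completely positive map that preserves states and intertwines gradings and modular groups. It preserves degrees and is a contraction on $L^2$. Its $L^2$-adjoint is again Markov [AC]. Markov maps $M\to N$ form a compact metrizable set in the weak operator topology. By [DZZ, §5], the equivariant ones correspond exactly to the modular fermionic transport plans.

Elements of different degrees are orthogonal, and $\varphi$ is a trace on the elements of degree one. If $x$ has degree $t$, the KMS condition gives
$$\|yx\|_2\le |t|^{-1/2}\|x\|\,\|y\|_2. \tag{1}$$

### 2.1 Cells

A *cell* is a finite-dimensional probability algebra. We write $A^n$ for $A^{\otimes n}$, and $a^{(i)}$ for $a$ placed in the $i$-th factor.

A *weighted space* is a finite-dimensional Hilbert space with an orthonormal basis labelled by weights $w\in\mathbb R^\times$. Its *mass* is $\sum|w|$. A cell $P$ that is a full matrix algebra is called a *matrix cell*. It equals $B(H_P)$ for a weighted space of mass one, with density matrix $\operatorname{diag}|w|$ and parity operator $\operatorname{diag}(\operatorname{sgn}w)$. The matrix unit $e_{xy}$ has degree $w_x/w_y$, and weights multiply under tensor products.

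Let $\nu_P(w)$ be the total mass of the basis vectors of weight $w$. As $n\to\infty$, the measure $\nu_{P^n}=\nu_P^{*n}$ has three properties.

* (W1) Its support has polynomial size.
* (W2) It concentrates on weights with $|w|=e^{-n(S(P)+o(1))}$.
* (W3) It is asymptotically invariant, in total variation, under each element of $\Gamma(P)$.

For (W3), it suffices to treat $t=w_x/w_y$. Conditioning on all letters other than $x,y$ leaves a translate of a binomial distribution on $t^{\mathbb Z}$.

A general cell is a weighted direct sum $A=\bigoplus_zp_zA_z$ of *components*, indexed by its minimal even central projections. The grading either fixes or interchanges simple summands. Each component is therefore a matrix cell, or a matrix cell tensored with the Clifford algebra $\mathrm{Cl}_1$. In both cases $A_z^2$ is a matrix cell.

A *module* over $A$ is a representation on a weighted space in which elements of degree $t$ multiply weights by $t$. Each component has an irreducible module $H_z$ of mass one that induces its state. For $\mathrm{Cl}_1$, use the weights $\pm\frac12$.

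Every module is a direct sum of modules $tH_z$, obtained by rescaling the weights by some $t\in\mathbb R^\times$. This follows from Schur's lemma, because the homogeneous parts of an intertwiner are intertwiners. The module $\bigoplus_zp_zH_z$ embeds $A$ in a matrix cell $\hat A$ with $S(\hat A)=S(A)$.

### 2.2 Tame maps

A map between cells is *tame* if it is a limit of finite compositions of embeddings of cells and their adjoints. This is a finite-dimensional version of factorizability [AD]. Tame maps are closed under composition, adjoints, limits, tensor products and direct sums, and hence under convex combinations.

**Lemma 1.**

(a) Let $A=\bigoplus p_iA_i$ and $B=\bigoplus q_jB_j$ be direct sums of cells. Let $\lambda$ be a coupling of $p$ and $q$, and let $T_{ij}:A_i\to B_j$ be tame. Then $T(a)_j=q_j^{-1}\sum_i\lambda_{ij}T_{ij}(a_i)$ is tame.

(b) Let $\pi:A\to B$ be a degree-preserving $*$-homomorphism of cells, possibly non-unital. Put $\eta=1-\sum_z\min(\varphi(z),\varphi(\pi z))$, summed over the components of $A$. Then some tame $T$ satisfies $\|Ta-\pi a\|_2\le2\sqrt\eta\,\|a\|$.

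*Proof.* (a) Factor $T$ as $A\to\bigoplus\lambda_{ij}A_i\to\bigoplus\lambda_{ij}B_j\to B$.

(b) By the description of modules, $\pi(A)\oplus\mathbb C(1-\pi1)$ is the cell with components $A_z$, of masses $\varphi(\pi z)$, and one scalar component. Apply (a) to a maximal coupling. Use the identity on matching components and $\varphi(\cdot)1$ otherwise. ∎

A map $\Phi:A\to B$ between matrix cells is *thermal* (compare [BHORS]) if
$$\Phi(a)=(\mathrm{id}\otimes\varphi)\,\theta(a\otimes1)$$
for matrix cells $R,R'$ and an isomorphism $\theta:A\otimes R\to B\otimes R'$.

**Lemma 2.** Every tame map between matrix cells is a limit of thermal maps.

*Proof.* The class $\mathcal T$ of such limits is closed under composition and adjoints. Since every cell embeds in a matrix cell, it suffices to show $\kappa\iota^*\in\mathcal T$ for embeddings $\iota:C\to P$ and $\kappa:C\to Q$ into matrix cells.

First we find $\Phi\in\mathcal T$ with $\Phi\iota=\kappa$. The embeddings give two $C$-module structures on $H_{P\otimes Q}$. Decompose them, and let $\mu_z(t)$ and $\mu'_z(t)$ be the total masses of the summands $tH_z$. Both $\mu_z$ and $\mu'_z$ have total mass $\varphi(z)$.

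Tensoring with $H_R$ convolves these measures with $\nu_R$. By (W3) we can choose $R$ so that $\sum_z\|\mu_z*\nu_R-\mu'_z*\nu_R\|_1$ is arbitrarily small. The two modules then have isomorphic submodules of mass close to one. Extend this isomorphism to a degree-one unitary $u\in P\otimes Q\otimes R$. Then $u\iota(c)u^*$ is close to $\kappa(c)$ in $L^2$. Take for $\Phi$ a limit point of the maps $E_Q\circ\operatorname{Ad}u|_P$.

It remains to show $E_C\in\mathcal T$, where we identify $C$ with $\iota(C)$. Let $\mathcal S$ consist of the maps $P\to P$ in $\mathcal T$ that fix $C$ pointwise. This is a closed semigroup, stable under adjoints. Choose an orthogonal projection $\Pi\in\mathcal S$ of minimal rank. For $T\in\mathcal S$, the projection $\lim_n(\Pi T^*T\Pi)^n$ must equal $\Pi$. So $T$ is isometric on the range of $\Pi$.

Let $x$ lie in that range, and let $y$ be a homogeneous element of the ordinary commutant of $C$ in $P$. Choose a two-dimensional $H_R$ with an off-diagonal matrix unit $r$ whose degree is inverse to that of $y$. The operator $X=y\otimes r+y^*\otimes r^*$ on $H_P\otimes H_R$ has degree one and commutes with $C$. Thus $E_P\circ\operatorname{Ad}e^{isX}|_P\in\mathcal S$.

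Isometry on $x$ forces $e^{isX}xe^{-isX}\in P$ for all $s$, so $[X,x]\in P$. As $1,r,r^*$ are linearly independent, $[y,x]=0$. The bicommutant theorem gives $x\in C$, so $\Pi=E_C$. ∎

Call a probability algebra *AF* if it has subcells $B_n$ with $E_{B_n}\to\mathrm{id}$ strongly. Homogeneous elements are then total in $L^2$. Block approximable systems are AF: take $B_n=\alpha_{-g_n}A_n$ for suitable $g_n\in\Lambda_{L_n}$.

**Lemma 3.** If $\iota,\kappa$ are embeddings of cells in an AF algebra, then $\kappa^*\iota$ is tame.

*Proof.* It suffices to approximate the inclusion of any subcell $C$ by tame maps $C\to B_n$. By Lemma 1(b), approximation by degree-preserving homomorphisms is enough.

Take homogeneous matrix units for each component. Functional calculus in the tracial degree-one algebras approximates the diagonal units by orthogonal degree-one projections in $B_n$. Let $v$ be a matrix unit from the first diagonal unit $e$ to another one $f$, and let $e_n,f_n$ be their approximants. The polar part of $f_nE_{B_n}(v)e_n$ has the same degree as $v$ and converges to it. Restrict these finitely many partial isometries to the meet of their initial projections. This meet still converges to $e$.

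If the component has a $\mathrm{Cl}_1$ factor, treat its odd symmetry under $e$ in the same way. The polar part is self-adjoint, and we restrict once more, to its support. The resulting elements satisfy the relations of $C$ exactly. ∎

A Markov map $T$ between AF algebras is *tame* if $\kappa^*T\iota$ is tame for all embeddings $\iota,\kappa$ of cells. By Lemma 3, embeddings and conditional expectations are tame. The class is closed under adjoints, convex combinations and weak limits. It is also closed under composition, since $T_2E_{B_n}T_1\to T_2T_1$.

Let $\mathcal J(M,N)$ be the nonempty compact space of tame equivariant maps $M\to N$.

## 3. A coding theorem

**Lemma 4.** Let $P,Q$ be matrix cells with $S(P)<S(Q)$. Let $P_Q$ be the span of the matrix units of $P$ with degree in $\Gamma(Q)$. For every $\delta>0$ there are $k$ and a tame $T:P^k\to Q^k$ such that
$$\|Tx^{(i)}\|_2^2\ge(1-\delta)\|x\|_2^2\qquad(x\in P_Q,\ 1\le i\le k).$$

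*Proof.* The loss of squared norm is a positive quadratic form. It therefore suffices to make it arbitrarily small on the matrix units in $P_Q$.

Choose a box $W\ni1$ in the finitely generated abelian group $\Gamma(Q)$ that is almost invariant under their degrees. Tile each coset of $\Gamma(Q)$ in $\mathbb R^\times$ periodically by sets $sW$. Let $p_s\in P^k$ project onto the weights in $sW$, and put $C=\bigoplus_sp_sP^kp_s$.

After a uniformly random translation of the tiling, two weights $w$ and $tw$ lie in different tiles with probability $|tW\setminus W|/|W|$. Hence for each $k$ some translation makes $\|x^{(i)}-E_Cx^{(i)}\|_2$ small for all our matrix units. This norm does not depend on $i$, and the bound does not depend on $k$.

Fix $W$ and let $k\to\infty$. Put $\nu=\nu_{Q^k}$ and $\nu^-(u)=\min_{g\in W}\nu(gu)$. By (W3), $\sum_u\nu^-(u)\to1$. For each $s$ and $u$, take
$$n(s,u)=\big\lfloor |s/u|\,\nu^-(u)\big\rfloor$$
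copies of the $C$-module $p_sH_{P^k}$, with weights rescaled by $u/s$.

A basis vector of weight $w\in sW$ contributes $n(s,vs/w)\le|w|\nu(v)/|v|$ vectors of weight $v$. Summing over basis vectors gives at most $\nu(v)/|v|$, which is the multiplicity of $v$ in $H_{Q^k}$. So these modules fit into $H_{Q^k}$. They define a degree-preserving homomorphism $\pi:C\to Q^k$ with
$$\frac{\varphi(\pi p_s)}{\varphi(p_s)}=\sum_un(s,u)|u/s|\ \ge\ \sum_u\big(\nu^-(u)-|u/s|\big)^+ .$$
Since $S(P)<S(Q)$, property (W2) makes $|u/s|$ exponentially small for typical $u$ and $s$. By (W1), the right side tends to one uniformly over typical $s$. Thus $\eta\to0$ in Lemma 1(b). Moreover $\|\pi y\|_2^2\ge\|y\|_2^2-\eta\|y\|^2$. Compose $E_C$ with the tame map given by that lemma. ∎

**Theorem 5.** Let $A$ and $B$ be cells, with $B=\bigoplus q_zB_z$ decomposed into components. Let $\Phi_z:A\to B_z$ be tame, and put $\Phi=(\Phi_z)_z:A\to B$. Suppose $\varepsilon>0$ and
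$$S(A)<(1+\varepsilon)\big(S(B)-S_c(B)\big).$$
For all large $n$ there is a tame $\Psi:A^n\to B^n$ such that
$$\big|\mathbb E_i\langle b^{(i)},\Psi a^{(i)}\rangle-\langle b,\Phi a\rangle\big|\le2\varepsilon,\qquad \mathbb E_i\|\Psi a^{(i)}\|_2^2\ge\|a\|_2^2-2\varepsilon$$
for all contractions $b\in B$ and all homogeneous contractions $a\in A$ with degree in $\Gamma(B)$.

*Proof.* **Step 1: matrix cells.** Suppose $A$ and $B$ are matrix cells. We find one $n$ for which both errors are at most $\varepsilon$. The idea is to reuse the maximally mixed part of the heat bath, in the spirit of [BWGE].

Choose $0<\varepsilon'<\varepsilon$ with $S(A)<(1+\varepsilon')S(B)$. By Lemma 2, it suffices to treat a thermal $\Phi$ and obtain errors below any prescribed number greater than $\varepsilon'$.

Let $\theta:A\otimes R\to B\otimes R'$ define $\Phi$. Enlarging both baths, assume $s=\min(S(R),S(R'))>0$. Since $S(R')-S(R)=S(A)-S(B)$, we can fix $0<\eta<s$ and an integer $J$ with
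$$S(R')-s+2\eta+s/J<\varepsilon'S(B). \tag{2}$$

Let $K\to\infty$, and let $U$ be the matrix cell with $D=\lceil e^{K(s-\eta)}\rceil$ weights equal to $1/D$. Consider the weights $w$ of $R^K$ with $\big|\log|w|+KS(R)\big|\le K\eta/2$. Sort the basis vectors of each such weight into groups of size $D$, and discard all ungrouped vectors. By (W1) and (W2), the discarded mass is $o(1)$.

Let the matrix cell $C$ have a basis vector of weight $Dw$ for each group of weight $w$, and one more carrying any discarded mass. Then $R^K$ and $U\otimes C$ share a list of weights of mass $1-o(1)$. Construct $C'$ from $R'^K$ in the same way. Counting basis vectors gives $S(C')\le K(S(R')-s+2\eta)$.

Two matrix cells that share a list of weights of mass $1-\delta$ have a common subcell $eXe\oplus\mathbb C(1-e)$. Here $X$ is either cell and $\varphi(e)=1-\delta$. Expectation followed by inclusion is a tame map between them. On a contraction $x$ of degree $t$, its loss of squared norm is at most
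$$\|x-exe\|_2^2\le\delta(1+|t|^{-1}), \tag{3}$$
by (1). The same bound holds after tensoring with the identity map of any cell.

Using two such maps and $\theta^{\otimes K}$, define one *round*:
$$A^K\otimes U\hookrightarrow A^K\otimes U\otimes C\to A^K\otimes R^K\cong B^K\otimes R'^K\to B^K\otimes C'\otimes U .$$
Perform $J$ rounds on successive copies of $A^K$, always with the same $U$. Restricting to the $A$ factors gives a tame map
$$\Psi_1:A^{JK}\to B^{JK}\otimes P,\qquad P=C'^J\otimes U.$$

The expectation of $\Psi_1a^{(i)}$ onto the $i$-th copy of $B$ is exactly $\Phi a$. Indeed, earlier operations leave $a^{(i)}$ unchanged, and later ones are state-preserving maps on other tensor factors. Since $J$ is fixed, (3) shows that the total loss of squared norm is $o(1)$.

By (2), $S(P)<S(B^m)$ for $m=\lceil\varepsilon'JK\rceil$. Put $Q=B^m$. If $a$ has degree in $\Gamma(B)$, then $\Psi_1a^{(i)}\in B^{JK}\otimes P_Q$. Run $k$ copies of $\Psi_1$ in parallel and apply Lemma 4 to $P^k$. This gives a tame map $A^{JKk}\to B^{(JK+m)k}$ with the same marginals and arbitrarily small loss.

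Finally, add $mk$ input copies of $A$ and apply the state to them. They contribute at most $m/(JK+m)\le\varepsilon'+o(1)$ to each error.

**Step 2: general cells.** Choose positive even integers $n_z$, with sum $n_0$, such that $n_z/n_0$ is very close to $q_z$. Then $\tilde B=\bigotimes_zB_z^{n_z}$ is a matrix cell with $\Gamma(\tilde B)=\Gamma(B)$. Also
$$S(\tilde B)\ge\sum_zn_z\big(S(B_z)-S_c(B_z)\big)>n_0S(A)/(1+\varepsilon).$$
Apply Step 1 to the expectation $\hat A^{n_0}\to A^{n_0}$ followed by $\bigotimes_z\Phi_z^{\otimes n_z}$. Restriction gives a code $A^{n_0k}\to\tilde B^k$.

For each $(z_1,\dots,z_n)$, form as many disjoint batches of indices as possible, each having $kn_z$ indices of every type $z$. Apply the code to each batch, and apply $\Phi_{z_i}$ at each leftover index. By Lemma 1(a), these maps combine into a tame $\Psi:A^n\to B^n$.

By the law of large numbers, the expected proportion of leftover indices tends to $1-\min_zq_zn_0/n_z$. This is arbitrarily small, so both estimates follow. ∎

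## 4. Blocks and periodic codes

**Lemma 6.** The limits $h$ and $h_c$ exist and do not depend on the block approximation. The invariant $h$ is monotone under equivariant embeddings.

*Proof.* Let $J$ be the modular conjugation and $\Omega$ the cyclic vector. For subcells $D$ and $B$, let $I(D:B)$ be the mutual information of the state $x'\otimes y\mapsto\langle\Omega,x'y\Omega\rangle$ on $JDJ\otimes B$. Direct computation gives
$$I(B:B)=2S(B)-S_c(B)=:I(B).$$

We use standard entropy inequalities [OP]. Data processing gives $I(D:B)\le I(B)$. For abelian $D$, Holevo's bound gives $I(D:B)\le S(B)$. For independent $D_j$ consisting of even elements, strong subadditivity gives $I(\bigvee_jD_j:B)\ge\sum_jI(D_j:B)$. Finally, if $E_B|_D$ is close to the inclusion, data processing and continuity on $JDJ\otimes D$ give $I(D:B)\ge I(D)-o(1)$.

Let $D$ be a block of period $L$ consisting of even elements, and let $(B_n,L_n)$ be a block approximation. All but a vanishing proportion of the algebras $\alpha_{Lj}D$, with $Lj\in\Lambda_{L_n}$, are close to being contained in $B_n$. Therefore
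$$\liminf\frac{I(B_n)}{L_n^d}\ge\frac{I(D)}{L^d},\qquad \liminf\frac{S(B_n)}{L_n^d}\ge\frac{S(D)}{L^d}\ \text{ if $D$ is abelian.} \tag{4}$$

For any block $A$, its even part $D$ satisfies $I(D)\ge I(A)-\log2$. A maximal abelian subalgebra of $D$ containing the density has entropy at least $S(A)-\log2$. Now let $A$ run through any block approximation, of the system itself or of a subsystem. For both $S$ and $I$, (4) bounds the resulting upper limit by the lower limit along $(B_n)$. All assertions follow. ∎

A block approximable system $M\ne\mathbb C$ contains a nonscalar element of degree one. Indeed, take $x\,\alpha_{Le_1}(x^*)$, where $x\neq0$ is a centred homogeneous element of a block of period $L$. Then (4) also gives $h(M)>0$.

If $A$ has period $L$, the algebra $A^{[k]}=\bigvee_{j\in\Lambda_k}\alpha_{Lj}A$ is a block of period $kL$ with no larger error. So two approximations can be given common periods, divisible by any prescribed integer. In particular, Bernoulli systems remain Bernoulli on restriction to $L\mathbb Z^d$.

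Tensor products and increasing unions of block approximable systems are block approximable, by tensoring blocks and making a diagonal choice. In particular, a countable tensor product of Bernoulli systems with summable entropies is Bernoulli. Its entropy is the sum of the entropies, and its group is generated by the groups of the factors.

Call a system *decoupled* if $h<\infty$, $h_c=0$, and it has a block approximation $(B_n)$ with the following property. There are tame maps $\Theta_{n,z}:B_n\to(B_n)_z$, one for each component, such that $\Theta_n=(\Theta_{n,z})_z$ satisfies
$$\mathbb E_{g\in\Lambda_{L_n}}\|\Theta_nE_{B_n}\alpha_gy-\alpha_gy\|_2^2\to0\quad\text{for all }y. \tag{5}$$
This property passes to $B_n^{[k_n]}$ by taking tensor powers. Bernoulli systems are decoupled, with $\Theta_n=\mathrm{id}$.

**Lemma 7.** A finitely dependent system with $h<\infty$ and $h_c=0$ is decoupled.

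*Proof.* Put $C=M(\Lambda_{m-r})$ and $B=M(\Lambda_{n-r})$. Then $B$ contains the product $C^k$ of $k=\lfloor n/m\rfloor^d$ translates of $C$.

Let $z$ label the components of $B$, and let $\xi=(\xi_1,\dots,\xi_k)$ label those of $C^k$. Their projections commute, so $z$ and $\xi$ are jointly distributed. The law $\mu$ of $\xi$ is a product measure. Let $\mu_z$ be its conditional law given $z$. Since $E_{C^k}(z)$ is even and central in $C^k$, multiplication by $z$ embeds $\bigoplus_\xi\mu_z(\xi)(C^k)_\xi$ in $B_z$.

Marton's inequality [Ma] gives a coupling $(\xi,\xi')$ of $\mu$ and $\mu_z$ with
$$\mathbb E_i\,\mathbb P(\xi_i\ne\xi_i')\le\sqrt{D(\mu_z\|\mu)/(2k)},$$
where $D$ denotes relative entropy. The mean of $D(\mu_z\|\mu)$ over $z$ is the mutual information of $z$ and $\xi$. It is at most $S_c(B)$.

Apply Lemma 1(a) to this coupling. Use the identity on the factors with $\xi_i=\xi_i'$ and $\varphi(\cdot)1$ on the others. Composing with $E_{C^k}$ and the embedding above gives tame maps $\Theta_z:B\to B_z$. For contractions $x_i$ in the $i$-th copy of $C$,
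$$\mathbb E_i\|\Theta x_i-x_i\|_2^2\le4\sqrt{S_c(B)/(2k)}.$$
For fixed $m$, this tends to zero as $n\to\infty$. Letting $m\to\infty$ slowly gives (5). ∎

A map is *periodic* if it is equivariant under some $L\mathbb Z^d$. Say that $(M,N)$ *has periodic codes* if the following holds. For every $T\in\mathcal J(M,N)$, every $\varepsilon>0$, and finitely many homogeneous $x\in M$ and $y\in N$, there is a periodic tame $\Psi:M\to N$ with
$$\big|\mathbb E_g\langle\alpha_gy,\Psi\alpha_gx\rangle-\langle y,Tx\rangle\big|<\varepsilon,\qquad\mathbb E_g\|\Psi\alpha_gx\|_2^2>\|x\|_2^2-\varepsilon. \tag{6}$$
The averages are over a period of $\Psi$.

**Proposition 8.** Let $M$ be block approximable and let $N\ne\mathbb C$ be decoupled. If $h(M)\le h(N)$ and $\Gamma(M)\subset\Gamma(N)$, then $(M,N)$ has periodic codes.

*Proof.* We may take the elements $x,y$ to be nonzero contractions. Choose approximations $(A_n)$ and $(B_n)$ with common periods, the second satisfying (5).

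Since $h(N)>0=h_c(N)$, the entropy hypothesis of Theorem 5 holds for large $n$, with $\varepsilon/3$ in place of $\varepsilon$. Every degree occurring in $N$ eventually occurs in $B_n$. So the degrees of the $x$ eventually lie in $\Gamma(B_n)$. We drop the index $n$.

Apply Theorem 5 to $\Phi_z=\Theta_zE_BT|_A$, with $k^d$ copies. This gives $\Psi_0:A^{[k]}\to B^{[k]}$. Let $\Psi$ be the expectation onto $\bigvee_j\alpha_{Lj}A$, followed by the tensor product of the $kL\mathbb Z^d$-translates of $\Psi_0$. It is periodic, and it is tame as a weak limit of finite products.

Write $g=Lj+r$ with $j\in\Lambda_k$ and $r\in\Lambda_L$. In (6), replace $\alpha_gx$ by $\alpha_{Lj}E_A\alpha_rx$, and $\alpha_gy$ by $\alpha_{Lj}E_B\alpha_ry$. The errors are $o(1)$ as $n\to\infty$, uniformly in $k$.

Average first over $j$, using Theorem 5. This gives the norm estimate. It also puts the averaged correlation within $2\varepsilon/3+o(1)$ of
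$$\mathbb E_r\langle\alpha_ry,\Theta E_B\alpha_rTx\rangle,$$
which tends to $\langle y,Tx\rangle$ by (5). ∎

## 5. Removing the period

Averaging the translates of a periodic code makes it equivariant, but destroys the norm estimate. Instead, we let the target system choose the translate.

**Lemma 9 (clock).** Let $N$ be an invariant subalgebra of a block approximable system $\tilde N$, and suppose $N$ contains a nonscalar element of degree one. Fix positive integers $L,L'$, a finite set $\mathcal Y\subset\tilde N$, and $\varepsilon>0$. There are a block $B\subset\tilde N$, of period $\ell$ divisible by $L'$, and a partition of unity into projections $(e_o)_{o\in(\mathbb Z/L)^d}$, such that:

1. $\operatorname{err}_B<\varepsilon$ on $\mathcal Y$;
2. the $e_o$ lie in the algebra generated by the even centres of finitely many $\alpha_{\ell j}B$, all with $j$ lexicographically positive;
3. $\mathbb E_{g\in\Lambda_\ell}\sum_o\langle e_{o+g},E_N\alpha_ge_o\rangle>1-\varepsilon$.

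*Proof.* **Step 1: choosing frequencies.** Fix a centred degree-one $y\in N$ with $\|y\|_2=1$. Fix a block approximation $(C_n,\ell_n)$ of $\tilde N$. For $g\in\ell_nj+\Lambda_{\ell_n}$, let $\tilde y_g$ be the expectation of $\alpha_gy$ onto $\alpha_{\ell_nj}C_n$. For a character $\theta\in\mathbb T^d$, put
$$Y_R(\theta)=R^{-d/2}\sum_{g\in\Lambda_R}\overline{\theta(g)}\,\alpha_gy,\qquad\tilde Y_R(\theta)=R^{-d/2}\sum_{g\in\Lambda_R}\overline{\theta(g)}\,\tilde y_g .$$
If $\ell_n\mid\ell\mid R$, then
$$\tilde Y_R(\theta)=(\ell/R)^{d/2}\sum_{j\in\Lambda_{R/\ell}}\overline{\theta(\ell j)}\,\alpha_{\ell j}\tilde Y_\ell(\theta). \tag{7}$$
The summands are independent and centred. Hence $F_n(\theta)=\|\tilde Y_R(\theta)\|_2$ is the same for all multiples $R$ of $\ell_n$. Parseval's identity gives
$$\int\|Y_R\|_2^2\,d\theta=1,\qquad\int\|Y_R-\tilde Y_R\|_2^2\,d\theta=\operatorname{err}_{C_n}(y).$$

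Comparing through a common multiple $R$ shows that $(F_n)$ is Cauchy in $L^2(\mathbb T^d)$, with a limit of norm one. So there is $a>0$ such that $\{F_n>a\}$ has measure greater than $2a$ for all large $n$. Fix an integer $m\ge1/a$. Let $0<\delta<a/2$, to be chosen in terms of $a,m,d,L,\varepsilon$ only.

Let $R$ run through the factorials. Parseval also gives $\int\|\alpha_gY_R-\theta(g)Y_R\|_2^2\,d\theta=O(|g|/R)$, which is summable in $R$. Combine this with Fatou's lemma. For large $n$, there is a compact set $K\subset\mathbb T^d$, of measure greater than $a$, on which
$$F_n>a,\qquad\liminf_R\|Y_R-\tilde Y_R\|_2<\delta,\qquad\|\alpha_gY_R-\theta(g)Y_R\|_2\to0\ \text{ for all }g. \tag{8}$$
Fix such an $n$ for which $C=C_n$ also has error less than $\varepsilon/2$ on $\mathcal Y$.

Kneser's inequality [K] states that $|K_1K_2|\ge\min(1,|K_1|+|K_2|)$ for nonempty compact subsets of a torus. It gives $|K^{m-1}|+|K|>1$, so $K^m=\mathbb T^d$. Write each of the $d$ characters $g\mapsto e^{-2\pi ig_s/L}$ as a product of $m$ elements of $K$. From now on, $\theta$ ranges over these $md$ elements.

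**Step 2: making the fields commute.** This step is an $L^2$ form of von Neumann's commuting macroscopic observables (compare [Og]). Put $\ell=k\ell_n$, where $k\to\infty$ through multiples of $L'$. Let $X_1,X_2,\dots$ be the finitely many real and imaginary parts of the $\tilde Y_\ell(\theta)$.

Each $X_i$ is $k^{-d/2}$ times a sum of uniformly bounded centred degree-one elements, one in each copy of $C$. Thus $\varphi(X_i^4)=O(1)$, and
$$\|[X_i,X_{i'}]\|_2=O(k^{-d/2}),\qquad\|[X_i,b]\|_2=O(k^{-d/2}),$$
uniformly for contractions $b$ in single copies of $C$. The first estimate uses that commutators of degree-one elements are centred.

Truncate the $X_i$ at a fixed height, changing each by less than $\delta/4$ in $L^2$. The commutator bounds survive. Indeed, decomposing by spectral projections gives $\|[f(X),b]\|_2\le\|[X,b]\|_2$ whenever $f$ is 1-Lipschitz and $X$ is self-adjoint of degree one.

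The truncations commute in the tracial ultraproduct of the degree-one parts of the $C^{[k]}$. They therefore lie within $\delta/4$ of the span of a finite partition of unity in the von Neumann algebra they generate. Lift this partition to partitions $(p_i)$ in the $C^{[k]}$, and let $D$ denote the span of $(p_i)$.

Approximating the $p_i$ by polynomials in the truncations and using (1), we get $\sup_b\|[p_i,b]\|_2\to0$ along the ultrafilter. Put $B=C^{[k]}\cap D'$, so that $E_Bb=\sum p_ibp_i$. For a suitable $k$, assertion 1 holds and
$$\|\tilde Y_\ell(\theta)-E_D\tilde Y_\ell(\theta)\|_2<\delta .$$
Fix this $k$. The algebra $D$ lies in the even centre of $B$.

**Step 3: reading the phases.** Define $Y'$ by replacing $\tilde Y_\ell$ with $E_D\tilde Y_\ell$ in (7). Independence gives $\|Y'-\tilde Y_R\|_2<\delta$, so $v=\|Y'\|_2>a/2$. Recall that $Y_R\in N$. By (8), there are arbitrarily large $R=R(\theta)$ with
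$$\|E_N\alpha_gY'-\theta(g)Y'\|_2<5\delta\qquad(g\in\Lambda_\ell).$$

The variable $Y'$ is a normalized sum of independent bounded classical variables. Its real or imaginary part has variance at least $v^2/2$. By the central limit theorem, we may therefore also arrange
$$\mathbb P(|Y'|\le\delta^{1/4}v)\le2\delta^{1/4}.$$

Let $(p_\omega)$ be the atoms of the algebra generated by all the translates of $D$ that occur. Then $\mathbb P_g(\omega,\omega')=\langle p_\omega,E_N\alpha_gp_{\omega'}\rangle$ is a coupling of the law $\varphi(p_\omega)$ with itself. Under this coupling,
$$\mathbb E|Y'(\omega')-\theta(g)Y'(\omega)|^2=2v^2-2\operatorname{Re}\langle\theta(g)Y',E_N\alpha_gY'\rangle\le20\delta v^2/a .$$
Consequently the phase $u=Y'/|Y'|$, set equal to 1 where $Y'=0$, satisfies
$$\mathbb E|u(\omega')-\theta(g)u(\omega)|\le\big(4+2\sqrt{20/a}\big)\delta^{1/4}.$$

Multiplying $m$ phases at a time gives unimodular functions $u_1,\dots,u_d$. The value $u_s(\omega')$ is close to $e^{-2\pi ig_s/L}u_s(\omega)$, with mean error at most $m$ times the bound above.

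Cut the circle into $L$ equal arcs from a uniformly random starting point, and number them counterclockwise. Two points at distance $r$ are separated with probability at most $Lr$. Let $o(\omega)\in(\mathbb Z/L)^d$ list the arcs containing the $u_s(\omega)$. For small $\delta$, some starting point gives
$$\mathbb E_{g\in\Lambda_\ell}\,\mathbb P_g\big(o(\omega)=o(\omega')+g\big)>1-\varepsilon .$$
Let the $e_o$ be the indicators of the level sets of $o(\cdot)$. This proves assertion 3. Translating them by a suitable element of $\ell\mathbb Z^d$ gives assertion 2. ∎

**Proposition 10.** Let $M$ and $N$ be AF subsystems of block approximable systems $\tilde M$ and $\tilde N$. Suppose $N$ contains a nonscalar element of degree one. If $(M,N)$ has periodic codes, then the embeddings form a dense $G_\delta$ in $\mathcal J(M,N)$.

*Proof.* Let $\Psi$ be tame with period $L$. Put $\Psi_o=\alpha_o\Psi\alpha_{-o}$ for $o\in(\mathbb Z/L)^d$. Fix finitely many homogeneous $x\in M$ and $y\in N$. We construct $T'\in\mathcal J(M,N)$ such that
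$$\|T'x\|_2^2\approx\mathbb E_o\|\Psi_ox\|_2^2,\qquad\langle y,T'x\rangle\approx\mathbb E_o\langle y,\Psi_ox\rangle, \tag{9}$$
with arbitrarily small errors.

Choose a block of $\tilde M$ with error less than $\delta$ on the $x$. Apply Lemma 9 with tolerance $\delta$ to the elements $y$ and $\Psi_ox$. Require $\ell$ to be divisible by $L$ and by the period of that block. Enlarge the block of $\tilde M$ to a block $A$ of period $\ell$, and put $\Phi_o=E_B\Psi_oE_M|_A$.

Define $\Xi$ as the expectation onto $\bigvee_j\alpha_{\ell j}A$, followed by
$$\prod_j\alpha_{\ell j}(a_j)\longmapsto\prod_j\alpha_{\ell j}\Big(\sum_oe_o\Phi_o(a_j)\Big).$$
Both products are finite and taken in the same order.

To see that $\Xi$ is a tame Markov map, restrict to a finite set $V$ of indices. First adjoin those copies of $B$, outside $V$, on which the controls $\alpha_{\ell j}e_o$ depend. Then go through $j\in V$ in decreasing lexicographic order, replacing the $j$-th copy of $A$ by a copy of $B$.

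By Lemma 9(2), the controls for step $j$ are even central projections in copies of $B$ that are already present. Each step is thus a direct sum of maps $\Phi_o\otimes\mathrm{id}$. It is tame, and in particular state-preserving. The maps for different $V$ are consistent, and their weak limit $\Xi$ has period $\ell$.

Set $T'=E_N\circ\mathbb E_{g\in\Lambda_\ell}\,\alpha_{-g}\Xi\alpha_g|_M$. Below, $\approx$ denotes an error whose mean square over $g\in\Lambda_\ell$ tends to zero with $\delta$. Lemma 9(3) gives $\alpha_ge_o\approx e_{o+g}$ and $E_Ne_o\approx e_o$. Using (1) and $\Psi_{o+g}\alpha_g=\alpha_g\Psi_o$, we obtain
$$\Xi\alpha_gx\ \approx\ w_g:=\sum_oe_{o+g}E_B\alpha_g\Psi_ox\ \approx\ \alpha_gw,\qquad w:=\sum_oe_o\Psi_ox\approx E_Nw .$$
The vector $w$ does not depend on $g$, so $T'x\approx w$.

The $e_o$ are independent of $B$, and $\mathbb E_g\varphi(e_{o+g})=L^{-d}$. Hence
$$\|w\|_2^2\approx\mathbb E_g\|w_g\|_2^2=\mathbb E_g\sum_o\varphi(e_{o+g})\|E_B\alpha_g\Psi_ox\|_2^2\approx\mathbb E_o\|\Psi_ox\|_2^2 .$$
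The same computation with $\langle E_B\alpha_gy,w_g\rangle$ gives the other half of (9).

By (6) and (9), the set $\{T:\|Tx\|_2^2>\|x\|_2^2-1/k\}$ is dense in $\mathcal J(M,N)$ for each homogeneous $x$ and each $k$. It is open, by lower semicontinuity of the norm. Intersect these sets over $k$ and over a countable total set of $x$. By Baire's theorem, the $L^2$-isometries form a dense $G_\delta$.

For an isometric Markov map, the positive element $T(x^*x)-T(x)^*T(x)$ has state zero, so it vanishes. Thus $T$ is multiplicative. ∎

## 6. Proofs of the main results

**Theorem 11.** If $M,N\neq\mathbb C$ are decoupled and have the same $h$ and $\Gamma$, then the isomorphisms form a dense $G_\delta$ in $\mathcal J(M,N)$.

*Proof.* Taking adjoints is a homeomorphism $\mathcal J(M,N)\to\mathcal J(N,M)$. By Propositions 8 and 10, for generic $T$ both $T$ and $T^*$ are embeddings. They are then mutually inverse. ∎

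The transport cost of [DZZ] is weakly continuous in $T$. For these systems, its minimum over tame plans therefore equals its infimum over isomorphisms.

### Proof of Theorem A

In (1) and (2), necessity follows from Lemma 6 and preservation of degrees. Sufficiency follows from Theorem 11 and from Propositions 8 and 10.

For (3), fix $t>0$ and $0<\lambda<1$. Let $N_{t,\lambda}$ be the quasi-free system with covariance $\lambda$ on $L^2[0,t)\otimes\ell^2(\mathbb Z^{d-1})$. The first generator of $\mathbb Z^d$ multiplies by $e^{2\pi is}$, and the others shift. For large $L$, put $t_L=\lfloor tL\rfloor/L$ and
$$f_j(s)=t_L^{-1/2}\,1_{[0,t_L)}(s)\,e^{2\pi ijs/t_L}\qquad(j\in\mathbb Z).$$
These functions are orthonormal, and multiplication by $e^{2\pi iLs}$ sends $f_j$ to $f_{j+Lt_L}$. So the vectors $f_j\otimes\delta_r$, with $0\le j<Lt_L$ and $r\in\{0,\dots,L-1\}^{d-1}$, generate a matrix block of period $L$.

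For $f\in C_c^\infty(0,t)$, the coefficients $\langle f_j,e^{2\pi igs}f\rangle$ decay rapidly in $|g-j/t_L|$, uniformly for large $L$. Hence these blocks approximate every polynomial in the $a(f\otimes\delta_r)$ and their adjoints. Each mode has weights $1-\lambda$ and $-\lambda$. Thus $N_{t,\lambda}$ is Bernoulli, with the invariants stated in Theorem C. This realizes every entropy with $\Gamma=\langle-q\rangle$, for any $q>0$.

To realize $\langle q\rangle$, take the even part of $N_{t,\lambda}\otimes N_{t,1/2}$, where $q=\lambda/(1-\lambda)$. Delete from the second block one of the two Majorana generators of the mode $f_0\otimes\delta_0$. This affects neither the approximation nor the entropy density. The product block becomes a matrix cell tensored with $\mathrm{Cl}_1$, and its even part is a full matrix algebra.

Countable tensor products with summable entropies now realize every $(h,\Gamma)$. ∎

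### Proof of Theorem B

A Bernoulli system has $h_c=0$, so necessity follows from Lemma 6. Conversely, if $h_c=0$, the system is decoupled by Lemma 7. By Theorems A(3) and 11, it is isomorphic to a Bernoulli system. ∎

### Proof of Theorem C

The system is the tensor product of its parts over the eigenspaces of $\varrho$. So assume $\varrho=\lambda$, and put $t=\int m_\lambda$. Call the system $N$, and put $N'=N_{t,\lambda}$. We show $N'\cong N$.

Realize the one-particle spaces as $L^2(X')$ and $L^2(X)$, where $X',X\subset\mathbb T^d\times\mathbb N$ have measure $t$. Both systems are AF subsystems of the block approximable quasi-free system on $L^2(\mathbb T^d\times\mathbb N)$.

The torsion points act ergodically on $\mathbb T^d$. By exhaustion, there is a measure-preserving bijection $X'\to X$ with countably many pieces, on each of which it is a torsion translation combined with a change of label in $\mathbb N$. It induces an isomorphism of probability algebras $v:N'\to N$.

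Let $N'_k$ and $N_k=v(N_k')$ be the subsystems belonging to the first $k$ pieces. They increase to $N'$ and $N$. The restriction $v|_{N_k'}$ is periodic, say with period $L_k$.

Let $T\in\mathcal J(N',N)$, and take finitely many homogeneous $x\in N'$ and $y\in N$. By approximation, assume $y\in N_k$. The map $v^{-1}E_{N_k}T$ is tame with period $L_k$. By Theorem 11 for the action of $L_k\mathbb Z^d$, it is weakly approximated by automorphisms $\pi$ of $N'$ with period $L_k$.

For $l\ge k$, the map $\Psi=E_{N_l}v\pi$ is tame and periodic. The quantities
$$\langle\alpha_gy,\Psi\alpha_gx\rangle=\langle v^{-1}\alpha_gy,\pi\alpha_gx\rangle,\qquad\|\Psi\alpha_gx\|_2=\|E_{N_l'}\pi\alpha_gx\|_2$$
have period $L_k$ in $g$. The first is close to $\langle y,Tx\rangle$ by the choice of $\pi$. The second tends to $\|x\|_2$ as $l\to\infty$. Also $\|\Psi^*\alpha_gy\|_2=\|y\|_2$.

So both $(N',N)$ and $(N,N')$ have periodic codes. Proposition 10, applied in both directions, gives an isomorphism. ∎

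### Proof of Corollary D

(1) This is a special case of Theorem A.

(2) The centralizers of the states $\rho^{\otimes\Lambda}$ make the Connes–Størmer shift finitely dependent. Their entropy is $|\Lambda|$ times that of $\rho$, and their centres have polynomial dimension by (W1). Every positive entropy occurs. Apply Theorems B and A.

(3) With the Markov trace, the Jones projections in intervals at mutual distance at least two generate independent algebras. The algebra generated by $1,e_1,\dots,e_{n-1}$ has at most $n+1$ simple summands. For $\kappa\le4$, its minimal projections have traces between $\kappa^{-n/2}$ and $(n+1)\kappa^{-n/2}$ [J]. Thus $h=\frac12\log\kappa$ and $h_c=0$. Apply Theorem B and (2).

(4) By [SV], the entropy is $\log2\int m$, where $m$ is the multiplicity function. This gives necessity. If $\int m$ is finite, apply Theorems C and A with $\varrho=\frac12$. If it is infinite, split the one-particle space into countably many invariant subspaces with $\int m=1$, and take the tensor product of the resulting isomorphisms. ∎

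### Proof of Theorem E

Let $X$ be a classical Bernoulli shift with finite alphabet and entropy $c$. Let $R_k$ be Connes–Størmer shifts with weights $(\eta_k,1-\eta_k)$. The numbers $\eta_k$ will be chosen successively, so small that $\sum h(R_k)<h-c$. Put
$$M_k=L^\infty(X)\otimes R_1\otimes\dots\otimes R_k .$$
Its centre is $Z_k=L^\infty(X)$. It has $h_c(M_k)=c$ and $h(M_k)=c+\sum_{j\le k}h(R_j)$.

The diagonal of $R_{k+1}$ is an independent sequence $m$ of markers of density $\eta_{k+1}$. The markers cut $\mathbb Z$ into intervals. Let $r_m$ reverse each interval. Embed $M_k$ in $M_{k+1}$ by sending $f(x)$ to $f(x\circ r_m)$ and fixing $R_1,\dots,R_k$. This embedding is equivariant and preserves the trace.

For a cylinder function $f\in Z_k$ and independent marker sequences $m,m'$,
$$\|E_{Z_{k+1}}f\|_2^2=\mathbb E\big[\,\overline{f(x\circ r_m)}\,f(x\circ r_{m'})\big].$$
As $\eta_{k+1}\to0$, the two factors read disjoint coordinates of $x$ with probability tending to one. So $E_{Z_{k+1}}f\to\varphi(f)$.

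On $M_k$ we have $E_{Z_{k+1}}=E_{Z_{k+1}}E_{Z_k}$. We can therefore choose the $\eta_k$ so that $E_{Z_k}x\to\varphi(x)$ for every $x$ in the inductive limit $M$. If $z$ is central in $M$, then $E_{M_k}z=E_{Z_k}z$, so $z$ is scalar.

Thus $M$ is a block approximable II$_1$ factor with $h_c(M)=c$ and $h(M)<h$. Tensor it with a Connes–Størmer shift to raise its entropy to $h$. By Theorem A(2), the result embeds in the Connes–Størmer shift of entropy $h$. Lemma 6 shows that different values of $c$ give non-conjugate systems, and that none is Bernoulli. ∎

We do not know whether every block approximable system $M\neq\mathbb C$ with $h<\infty$ and $h_c=0$ is Bernoulli. Finite dependence enters the proof of Theorem B only through Lemma 7.
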